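\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}

\title[Extended states for random Floquet equations]{Extended states and unbounded heating for random Floquet Schr\"odinger equations}
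\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on $\R^d$ with a smooth bounded random potential that is stationary in space and periodic in time. For $d\geq 6$ and any strength of the disorder, we prove that the absolutely continuous spectrum of the Floquet operator is almost surely the whole unit circle. We also find the long-time behavior of the extended states that we construct: the momentum divided by $t^{1/5}$ and the position divided by $t$ have explicit limit laws. For periodic kicks by a fixed random potential, absolutely continuous spectrum and diffusive growth of the momentum hold for all $d\geq 3$. In both models the particle meets the same disorder in every period. We control recollisions by absorbing the part of the wave that approaches a piece of the disorder on which it already depends.
\end{abstract}

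\maketitle

\section{Introduction}
This paper concerns the equation
\begin{equation}\label{eq:schro}
i\partial_t\psi=H_0\psi+V(t,x)\psi,\qquad H_0=-\tfrac12\Delta,\quad x\in\R^d,
\end{equation}
where $V$ is random, does not decay, and is periodic in $t$. Black, Drogin and Hern\'andez \cite{BDH} studied random Floquet systems of this kind at small coupling $\lambda$. They showed that the propagator stays close to the free one for times up to about $\lambda^{-2}$, and deduced frequency localization of Floquet states. Two questions lie beyond that time scale. Are there extended states? And how does a particle move between energy shells as $t\to\infty$ with the coupling fixed?

We answer both in the dimensions where the expected momentum diffusion is transient. No smallness of $V$ is assumed.
\begin{itemize}
\item For $d\geq6$, the Floquet operator almost surely has absolutely continuous spectrum at all quasienergies.
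\item High-frequency data are close to extended states whose kinetic energy grows like $t^{2/5}$. We compute the limit laws of their momentum and position.
\item If the potential acts by periodic kicks, absolutely continuous spectrum and unbounded heating hold for $d\geq3$.
\end{itemize}

\subsection{Model and main results: smooth drives}
Let $\Omega=\prod_{j\in\Z^d}\Omega_j$ be a product probability space. We call the coordinate $\omega_j$ the \emph{cell} $j$. The potential is real and satisfies the following.
\begin{itemize}
\item[(A1)] $V$ is smooth and $1$-periodic in $t$. It is bounded, together with each derivative, by deterministic constants.
\item[(A2)] There is $\rho\geq1$ such that $V(\cdot,x)$ depends only on the cells with $|x-j|\leq\rho$.
\item[(A3)] The law of $V$ is invariant under isometries of $\R^d$, and $\E V=0$.
\end{itemize}
An example is
\[
V(t,x)=(\lambda_0+\lambda\cos2\pi t)\sum_k g_kV_0(x-y_k),\qquad \lambda_0\in\R,\ \lambda\neq0.
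\]
Here $V_0\in C_c^\infty$ is radial, the $g_k$ are independent signs, and the $y_k$ are those points of a Poisson process that have no other point within distance one. This is an isotropic version of the model in \cite{BDH}, without a spatial cutoff. Other periods reduce to period one by scaling.

Let $U(t,s)$ be the propagator of \eqref{eq:schro}, and let $U=U(1,0)$ be the Floquet operator.

\begin{theorem}\label{thm:ac}
Let $d\geq6$, assume \textup{(A1)--(A3)}, and assume $\partial_tV\not\equiv0$. Then almost surely the absolutely continuous spectrum of $U$ is the whole unit circle.
\end{theorem}

To describe the dynamics, set
\begin{equation}\label{eq:ab}
\begin{gathered}
\Gamma(\tau,y)=\int_0^1\E V(t,0)V(t+\tau,y)\,dt,\\
a=-\int_0^\infty\partial_\tau^2\Gamma(0,re_1)\,dr,\qquad b=-\int_0^\infty\partial_{y_2}^2\Gamma(0,re_1)\,dr.
\end{gathered}
\end{equation}
The function $\Gamma$ is radial in $y$, even in $\tau$, and vanishes for $|y|>2\rho$. The Fourier transforms of $\Gamma(0,\cdot)$ and $-\partial_\tau^2\Gamma(0,\cdot)$ are radial, nonnegative and not identically zero. Writing the line integrals in \eqref{eq:ab} as integrals over a hyperplane in frequency shows that $a,b>0$. Let $\mu$ and $\nu$ be the probability measures on $\R^d$ given by
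\[
d\mu=c\,e^{-|p|^5/25a}\,dp,\qquad \int e^{i\xi\cdot x}d\nu(x)=\cosh(v|\xi|)^{-d/5},\qquad v^2=\frac{25a}{d(d-1)b}.
\]
Multiplying $V$ by a nonzero constant does not change $\nu$.

We write $p=-i\nabla$ and $\cH=L^2(\Omega;L^2(\R^d))$. The norm $\|\cdot\|$ and the inner product $(\cdot,\cdot)$ are those of $\cH$, so they include the expectation.

\begin{theorem}\label{thm:main}
Under the hypotheses of Theorem~\ref{thm:ac}, there is a linear contraction $\psi\mapsto\psi^+$ from $L^2(\R^d)$ to $\cH$ with the following properties.
\begin{enumerate}
\item[(i)] \textbf{Extended states:} Almost surely $\psi^+$ lies in the absolutely continuous subspace of $U$.
\item[(ii)] \textbf{Approximation at high frequency:} If $\psi_L(x)=L^{d/2}\psi(Lx)$, then $\|(\psi_L)^+-\psi_L\|\to0$ as $L\to\infty$.
\item[(iii)] \textbf{Limit laws:} Let $\Phi_t=U(t,0)\psi^+$. For every bounded continuous $f$,
\[
\lim_{t\to\infty}\big(\Phi_t,f(p/t^{1/5})\Phi_t\big)=\|\psi^+\|^2\!\int f\,d\mu,\qquad
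\lim_{t\to\infty}\big(\Phi_t,f(x/t)\Phi_t\big)=\|\psi^+\|^2\!\int f\,d\nu.
\]
\end{enumerate}
\end{theorem}

By (ii), the solution with the deterministic initial state $\psi_L$ obeys the same laws as $t\to\infty$, up to an error that vanishes as $L\to\infty$. Heating does not require the initial state to be concentrated at high frequency.

\begin{corollary}\label{cor:growth}
Suppose $\hat\psi\neq0$ almost everywhere, as holds for every Gaussian and every nonzero compactly supported $\psi$. Then
\[
\liminf_{t\to\infty}\|1_{\{|p|\geq t^{1/5}\}}U(t,0)\psi\|>0.
\]
In particular $\E\|U(t,0)\psi\|_{H^s}^2\geq c\,t^{2s/5}$ for all $s>0$ and all large $t$.
\end{corollary}

\subsection{Kicked systems}
Kicks transfer energy faster than a smooth drive, and the results then reach dimension three.

\begin{theorem}\label{thm:kick}
Let $d\geq3$, let $V=V(x)\not\equiv0$ satisfy \textup{(A1)--(A3)}, and let $U=e^{-iH_0}e^{-iV}$. Then almost surely the absolutely continuous spectrum of $U$ is the whole unit circle. Moreover, there is a linear contraction $\psi\mapsto\psi^+$ satisfying \textup{(i)} and \textup{(ii)} such that, for bounded continuous $f$,
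\[
\lim_{n\to\infty}\big(U^n\psi^+,f(p/\sqrt n)U^n\psi^+\big)=\|\psi^+\|^2\int f(p)\frac{e^{-|p|^2/4D}}{(4\pi D)^{d/2}}\,dp,\qquad D=\tfrac12\E(\partial_1V)^2.
\]
\end{theorem}

We do not exclude singular spectrum alongside the absolutely continuous spectrum, and our limit laws are averaged over the disorder. The method gives no result for smooth drives in $d\leq5$.

\subsection{Overview of the proof}
A particle of speed $P\gg1$ that always meets new disorder changes direction in time $P^3$ and changes speed in time $P^5$. Its speed diffuses with generator $a\nabla_p\cdot|p|^{-3}\nabla_p$, which is transient exactly when $d\geq6$. The difficulty is that the disorder is never renewed. A classical trajectory can be stopped when it first comes close to itself, but a wave has no trajectory to stop.

Our substitute is a family of commuting projections on $\cH$. Let $\E_j$ be the average over the cell $j$, and let $Q_j=1-\E_j$. We regard $Q_j\Psi$ as the part of $\Psi$ that has already scattered at $j$. We compare three evolutions, with generators
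\[
-i(H_0+V),\qquad -i(H_0+V)-w_0(p),\qquad -i(H_0+V)-w_0(p)-W_1.
\]
Here $w_0\approx|p|^{-d-\delta}$ mainly absorbs slow particles, while $W_1=\sum_j\Op(h_j)Q_j$ absorbs $Q_j\Psi$ just before it reaches $j$ again.

Under the third evolution, the disorder directly ahead of the particle is effectively independent of the state. Classical Lyapunov functions therefore give operator inequalities. Applying these to each $Q_j\Psi$ shows that $W_1$ is rarely triggered, so the third evolution is close to the second. This step needs no a priori bound on return amplitudes.

The second evolution differs from the first by $w_0$, which has finite trace per unit volume. A trace class scattering argument then produces a wave operator whose range is absolutely continuous for almost every $\omega$.

\subsection{Related work}
For static potentials at weak coupling, kinetic and diffusive limits on time scales that are powers of $\lambda^{-1}$ were proved in \cite{EY,ESY,BDH2}. A recent preprint \cite{OAI} obtains absolutely continuous spectrum for the static Anderson model on $\Z^d$, $d\geq3$, at weak disorder. We do not use these results. Our mechanism is specific to the continuum, where the drive carries the particle to energies at which any fixed potential is weak. On the lattice, localization can survive periodic driving \cite{SW,DH}. On the torus, smooth potentials allow only subpolynomial growth of Sobolev norms \cite{Bou}, in contrast with Corollary~\ref{cor:growth}.

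The exponent $2/5$ was predicted for potentials that decorrelate in time, by Golubovi\'c, Feng and Zeng \cite{GFZ} in one dimension and by Rosenbluth \cite{Ros} in general. Aguer, De Bi\`evre, Lafitte and Parris \cite{ADLP} predicted it, together with $|x|\sim t$, for classical particles among time-periodic scatterers. Soret and De Bi\`evre \cite{SD} proved the energy law for $d>5$ and fast initial data, in a Markov chain model that neglects recollisions. Rigorous quantum results on energy growth, such as \cite{EKS,HKOS}, use noise that is Markovian or white in time.

Several ingredients of the proof have classical origins. Stopping a trajectory before it recollides is the idea of Kesten and Papanicolaou \cite{KP}. Dolgopyat and Koralov \cite{DK} used the acceleration of a classical particle in a static nongradient force field to control it for all time. Section~\ref{sec:avg} is a version of the perturbed test function method \cite{PSV}, and the $Q_j$ generate Hoeffding's decomposition \cite{Hoe}. Section~\ref{sec:wave} adapts Pearson's proof of the Kato--Rosenblum theorem \cite{Pea} to contractions and to the trace per unit volume. For self-adjoint operators in semifinite von Neumann algebras, that theorem is due to Li, Shen, Shi and Wang \cite{LSSW}.

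\subsection*{Outline of the paper}
Section~\ref{sec:calc} sets up the symbol calculus, and Section~\ref{sec:avg} computes the effective generator. Section~\ref{sec:rec} bounds the recollisions, and Section~\ref{sec:wave} removes the absorption. Theorems~\ref{thm:ac} and~\ref{thm:main} and Corollary~\ref{cor:growth} are proved in Section~\ref{sec:cons}, and Theorem~\ref{thm:kick} in Section~\ref{sec:kick}. The appendix contains a G\aa rding inequality.

\subsection*{Notation and conventions}
\begin{itemize}
\item The Fourier transform is unitary, and $\langle x\rangle=(1+|x|^2)^{1/2}$.
\item For a function $u(x,p)$ and $j\in\Z^d$, we write $u_j(x,p)=u(x-j,p)$.
\item We put $\hat p=p/|p|$, $\ell=-x\cdot\hat p$ and $x_\perp=x+\ell\hat p$. Thus $\ell>0$ means that the origin is ahead of the particle. Note that $p\cdot\nabla_x\ell=-|p|$ and $p\cdot\nabla_xx_\perp=0$.
\item Constants may depend on $d$ and on the law of $V$. They do not depend on $t$ or $j$. They do not depend on the parameter $K$ below until $K$ is fixed.
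\end{itemize}

\section{Symbols with values in operators on the disorder}\label{sec:calc}
Let $\delta=1/(20d)$, and let $K$ be large. Fix a smooth nondecreasing function $P_1\geq\frac12$ that is constant near $0$ and equals $r$ for $r\geq1$. Put $P=KP_1(|p|/K)$. Then $P\geq K/2$, and $P=|p|$ for $|p|\geq K$.

Let $\Theta$ equal $0$ on $(-\infty,0]$ and $1$ on $[\frac12,\infty)$, with $\Theta'(r)=c\exp(-\frac1r-\frac1{1/2-r})$ in between. Each of the functions $f=\Theta,\ 1-\Theta,\ \Theta'$ satisfies
\begin{equation}\label{eq:flat}
|f^{(k)}|\leq C_{k,\eta}f^{1-\eta}\qquad(k\geq0,\ 0<\eta<1),
\end{equation}
and so does a Gaussian. Put $\zeta_i=\Theta(|p|/K-i)$ for $i=1,2,3$.

Let $\varpi(x)$ be $\langle x\rangle^{-\theta}$ for some $\theta\geq0$, or a translate of it. Unless stated otherwise, $\varpi=1$. A \emph{symbol of order $k$} is a smooth function $u(x,p)$, possibly depending on $t$, with values in the bounded operators on $L^2(\Omega)$, such that
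\[
\|\partial_x^\beta\partial_p^\alpha u\|\leq C_{\alpha\beta}P^{k-\delta|\alpha|}\varpi.
\]
Random variables act by multiplication. A symbol of every order is \emph{negligible}. We write $\Op(u)$ for the Weyl quantization on $\cH$.

We use two standard facts \cite[\S\S18.5--18.6]{Hor}, which also hold for operator-valued symbols. First, symbols of order $0$ give bounded operators. Second, $\Op(u)\Op(u')=\Op(u\#u')$, where orders add, the factors $\varpi$ multiply, and
\begin{equation}\label{eq:moyal}
u\#u'\sim\sum_{\alpha,\beta}\frac{(i/2)^{|\alpha|}(-i/2)^{|\beta|}}{\alpha!\beta!}\,\partial_x^\alpha\partial_p^\beta u\;\partial_p^\alpha\partial_x^\beta u'.
\end{equation}
Truncating at $|\alpha|+|\beta|<N$ leaves a remainder whose order is lower by $\delta N$. Both facts are uniform in $K$, and both remain true when $\delta=0$.

We also need relative bounds. For Hermitian $u$ and $g\geq0$, write $u\prec g$ if
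\[
\pm u\leq C_{\eta,N}(P^\eta g+P^{-N}\varpi)\qquad\text{for all }\eta,N>0,
\]
pointwise as operators on $L^2(\Omega)$. Let $S(g)$ be the set of Hermitian symbols with $\partial_x^\beta\partial_p^\alpha u\prec P^{-\delta|\alpha|}g$ for all $\alpha,\beta$, and let $S^-(g)=\bigcup_{c>0}S(P^{-c}g)$. A \emph{weight} is a symbol $g\geq0$ with $g\in S(g)$. By \eqref{eq:flat}, the cutoffs that we build from $\Theta$ are weights.

Membership in $S(g)$ can be checked term by term in \eqref{eq:moyal}. For example, let $u\in S(g)$ and $u'\in S(g')$. Suppose that, at each point, $g$, $u$ and the derivatives of $u$ commute with $g'$, $u'$ and the derivatives of $u'$. Then
\begin{equation}\label{eq:anti}
uu'\in S(gg'),\qquad u\#u'+u'\#u-2uu'\in S^-(gg').
\end{equation}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:gard}
Let $g$ be a weight with $g\geq cP^{-k}\varpi$ for some $c,k>0$. Let $u\in S(P^{-c'}g)$ with $c'>0$. If $K$ is large enough, then $\pm\Op(u)\leq\Op(g)$. The threshold for $K$ depends on $u$ only through $c'$ and finitely many of the constants in the definition of $S(P^{-c'}g)$.
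\end{lemma}

We record two consequences. If $g'\leq g$ is a weight, then $\Op(g')\leq2\Op(g)$, by the lemma applied to $2g-g'$. Also, once $K$ is fixed, multiplying $u$ by a small constant gives
\begin{equation}\label{eq:fixedK}
\pm\Op(u)\leq C\Op(g),
\end{equation}
even if the constants for $u$ depend on $K$.

The Heisenberg derivative $\partial_t\Op(u)+i[H_0+V,\Op(u)]$ has symbol $\cD u=\cD_0u+\cV u$, where $\cD_0=\partial_t+p\cdot\nabla_x$ and $\cV u=i(V\#u-u\#V)$. If $u$ and $V$ commute pointwise, together with their derivatives, then
\begin{equation}\label{eq:V}
\cV u\sim\sum_{|\alpha|\text{ odd}}c_\alpha\,\partial^\alpha V\,\partial_p^\alpha u=-\nabla V\cdot\nabla_pu+\tfrac1{24}\nabla^3V:\nabla_p^3u+\cdots
\end{equation}
with real constants $c_\alpha$.

\section{Averaging along free trajectories}\label{sec:avg}
In this section we show that, up to small corrections, $\cD$ acts on slowly varying functions of $t$, $x$ and $z=P^5$ as $\partial_t+\cG$, where
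\begin{equation}\label{eq:G}
\cG=25a\,z\partial_z^2+5ad\,\partial_z+\frac{z}{d(d-1)b}\Delta_x.
\end{equation}

A \emph{local field of length $r$} is a real random function $Y(t,x,p)$, defined for $|p|\geq1$ and $1$-periodic in $t$, with three properties:
\begin{itemize}
\item it is a fixed functional of $t$, $p$ and the translate $V(\cdot,x+\cdot)$;
\item it depends only on cells within distance $\rho$ of the segment $[x,x+r\hat p]$;
\item it satisfies $|\partial_{t,x}^\beta\partial_p^\alpha Y|\leq C_{\alpha\beta}|p|^{-|\alpha|}$.
\end{itemize}
Its \emph{average} $\bar Y=\int_0^1\E Y\,dt$ depends only on $p$. For $Y$ of length at most $4\rho$, define
\[
\cI Y=\int_0^{4\rho}(Y-\E Y)\Big(t+\frac r{|p|},x+r\hat p,p\Big)dr,\qquad \cJ Y=\int_0^t(\bar Y-\E Y)\,dt',\qquad \cC Y=\frac{\cI Y}{|p|}+\cJ Y.
\]
These are local fields, longer than $Y$ by at most $4\rho$. The fundamental theorem of calculus gives
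\begin{equation}\label{eq:cell}
\cD_0\,\cC Y=\bar Y-Y+Y^\to,\qquad Y^\to=(Y-\E Y)\Big(t+\frac{4\rho}{|p|},x+4\rho\hat p,p\Big).
\end{equation}

Let $c$ stand for a real deterministic symbol supported in $|p|\geq3K$. A \emph{corrector} is a finite sum of terms $cY$ with $Y$ of length at most $8\rho$. A \emph{forward term} is a finite sum of terms $cY^\to$ with $Y$ of length at most $4\rho$.

Forward terms have mean zero and involve only cells ahead of the particle. We measure the dependence on those cells by the weight
\begin{equation}\label{eq:Q}
\cQ=\sum_j\sigma_jQ_j,\qquad\sigma=\zeta_2\,e^{3\ell}\,\Theta(\ell-2\rho)\,\Theta(13\rho-\ell)\,\Theta(2\rho-|x_\perp|).
\end{equation}
At each point this sum has a bounded number of nonzero terms.

\begin{lemma}\label{lem:forward}
A forward term $B$ of order $k$ belongs to $S(P^{-13}\varpi+P^{2k+13}\varpi\cQ)$.
\end{lemma}
\begin{proof}
Fix $(x,p)$ with $|p|\geq3K$. Let $J$ be the set of cells within distance $\rho$ of $[x+4\rho\hat p,x+8\rho\hat p]$, and let $\Pi=\prod_{j\in J}\E_j$. Since $\sigma_j\geq1$ for $j\in J$, we have $1-\Pi\leq\cQ$. Each derivative $B'$ of $B$ at $(x,p)$ has mean zero and depends only on $J$, so $\Pi B'\Pi=0$. Hence $\pm B'\leq\|B'\|(\eps+\eps^{-1}\cQ)$ for every $\eps>0$. Take $\eps=P^{-k-13}$.
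\end{proof}

We first treat a real function $f(p)$, regarding \eqref{eq:V} as a formal series and omitting the cutoff at low momentum. A \emph{term of degree $m$} is an expression $|p|^{|\alpha|-m}Y\partial^\alpha f$, where $Y$ is a local field that does not depend on $f$. We write $O_m$ for a sum of terms of degree at least $m$, with finitely many of each degree. The summand with index $\alpha$ in \eqref{eq:V} raises the degree by $|\alpha|$. Let $\Delta_S$ be the Laplacian in the variable $\hat p$ on the unit sphere.

\begin{lemma}\label{lem:avg}
There are a corrector $\phi=O_2$ and a forward term $B=O_1$ such that
\begin{equation}\label{eq:ang}
\cD(f+\phi)=b|p|^{-3}\Delta_Sf+B+O_5.
\end{equation}
If $f$ is radial, they can be chosen so that
\begin{equation}\label{eq:rad}
\cD(f+\phi)=a\nabla\cdot(|p|^{-3}\nabla f)+B+O_6.
\end{equation}
\end{lemma}
\begin{proof}
We use the following rule. \emph{A term $cY$ of degree $m$, with $Y$ of length at most $4\rho$, can be replaced by $c\bar Y+O_{m+2}$ at the cost of a corrector and a forward term, both $O_m$.} To see this, add the corrector $c\,\cC Y$ and use \eqref{eq:cell}. The new terms are
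\[
\cV(c\,\cC Y)=-\nabla V\cdot\nabla_p(c\cJ Y)+O_{m+2}.
\]
The explicit term has degree $m+1$, length zero and expectation zero. Its own corrector therefore has no $\cJ$ part and is $O_{m+2}$, which proves the rule.

For \eqref{eq:ang}, add the corrector $\phi_1=-|p|^{-1}\cI(\nabla V)\cdot\nabla f$. It removes the leading term of $\cV f$. What is left is a forward term, a term of degree $3$ that is linear in $V$, the term $-\nabla V\cdot\nabla_p\phi_1$ of degree $3$, and $O_5$. The linear term has average zero. The other has average $\nabla\cdot(|p|^{-1}\mathsf D\nabla f)$, where
\begin{equation}\label{eq:Dmatrix}
\mathsf D=\overline{\nabla V\otimes\cI\nabla V}=-\int_0^{4\rho}\nabla_y^2\Gamma\Big(\frac r{|p|},r\hat p\Big)dr=b(1-\hat p\otimes\hat p)+O(|p|^{-2}).
\end{equation}
We used that $\Gamma$ is even in $\tau$ and radial in $y$. The error in \eqref{eq:Dmatrix} obeys the corresponding derivative bounds. The rule now gives \eqref{eq:ang}.

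For \eqref{eq:rad}, let primes denote derivatives in $|p|^2/2$, so that $f^{(k)}$ has degree $2k$. Put
\[
u=f+f'V+\tfrac12f''V^2-\tfrac1{24}\big(f'''(p\cdot\nabla)^2V+3f''\Delta V\big).
\]
We have $\nabla^3V:\nabla^3f=f'''(p\cdot\nabla)^3V+3f''p\cdot\nabla\Delta V$. Hence the terms of degrees $1$ and $3$ in $\cD u$ cancel, and
\[
\cD u=f'\partial_tV+R+O_6.
\]
Here $R$ consists of terms of degrees $4$ and $5$ and length zero. Their random factors are either linear in $V$ or of the forms $V\partial_tV$, $V^2\partial_xV$, $V\partial_x^3V$ and $\partial_xV\partial_x^2V$. All of these have average zero, by periodicity, stationarity and the evenness of $\Gamma$ in $y$. The rule therefore removes $R$.

Next add the corrector $\phi_1=f'|p|^{-1}\cI(\partial_tV)$, of degree $3$. It removes $f'\partial_tV$ and produces $-\nabla V\cdot\nabla_p\phi_1+O_6$. The explicit term has degree $4$, and its average is
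\[
\nabla_p\cdot\Big(\frac{f'}{|p|}\int_0^{4\rho}\nabla_y\partial_\tau\Gamma\Big(\frac r{|p|},r\hat p\Big)dr\Big).
\]
By Taylor's formula in $\tau$ and integration by parts in $r$, the integral equals $a|p|^{-1}\hat p+O(|p|^{-3})$. So the average is $a\nabla\cdot(|p|^{-3}\nabla f)+O_7$, and the rule gives \eqref{eq:rad}.
\end{proof}

\begin{proposition}\label{prop:gen}
Let $F(t,x,z)$ be real with $|\partial_{t,x,z}^\beta F|\leq C_\beta z^{-|\beta|}g$, where $g\leq C\varpi$ is scalar. Regard $F$ as a symbol by setting $z=P^5$. Then there are a corrector $\phi\in S(P^{-1}g)$ and a forward term $B\in S(P^{-1}g)$ such that
\[
\cD(F+\phi)-B-(\partial_t+\cG)F\in S\big((P^{-6}+1_{\{|p|\leq4K\}})g\big).
\]
\end{proposition}
\begin{proof}
Let
\[
F'=\frac{|p|^3\,p\cdot\nabla_xF}{(d-1)b},\qquad F''=\frac{|p|^6\big((p\cdot\nabla_x)^2-|p|^2\Delta_x/d\big)F}{2d(d-1)b^2}.
\]
These have sizes $g/|p|$ and $g/|p|^2$. In $\hat p$ they are spherical harmonics of degrees one and two, so
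\[
p\cdot\nabla_x(F+F')+b|p|^{-3}\Delta_S(F'+F'')=\frac z{d(d-1)b}\Delta_xF.
\]
Also $a\nabla_p\cdot(|p|^{-3}\nabla_pF)=25az\partial_z^2F+5ad\partial_zF$.

Apply \eqref{eq:rad} to $F$ and \eqref{eq:ang} to $F'+F''$, with $(t,x)$ as parameters. The terms not yet accounted for are $\partial_tF'$, $\cD_0F''$, and $\cD_0$ acting on the deterministic coefficients of the correctors. On these deterministic functions $\partial_t$ gains $|p|^{-5}$ and $p\cdot\nabla_x$ gains $|p|^{-4}$. So all of these terms are in $S(P^{-6}g)$.

Let $\phi$ be $\zeta_3$ times the sum of $F'$, $F''$ and the correctors, and multiply the forward terms by $\zeta_3$ as well. This changes no term of the expansion on $|p|\geq4K$. On $|p|\leq4K$ every term is in $S(g)$.
\end{proof}

\section{Recollision bounds}\label{sec:rec}
Define the absorbing symbol $w=w_0+w_1$ by
\[
w_0=K^2(K/P)^{d+\delta},\qquad w_1=\sum_jh_jQ_j,
\]
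\[
h=\zeta_1P^{1+\delta}\,\Theta(\ell-10\rho)\,\Theta(14\rho-\ell)\,\Theta(3\rho-|x_\perp|).
\]
Put $W=\Op(w)$ and $W_1=\Op(w_1)$. Both commute with every $Q_j$, and $W\geq0$ by Lemma~\ref{lem:gard}. For a deterministic Schwartz function $\psi$, let $\Psi_t\in\cH$ solve
\begin{equation}\label{eq:damped}
\partial_t\Psi=-i(H_0+V)\Psi-W\Psi,\qquad\Psi_0=\psi.
\end{equation}
For fixed $K$, the operator $W$ has order $1+\delta<2$. Thus $-iH_0-W$ generates a contraction semigroup, and its $k$th power has domain $H^{2k}$. Since $V$ is bounded on these spaces, $\Psi_t$ exists and lies in every Sobolev space, and its norm is nonincreasing. This justifies the differentiations below.

The goal of this section is the following estimate.

\begin{proposition}\label{prop:main}
Let $d\geq6$. One can choose $n_0\geq14$, and then $K$, so that with $g_*=P^{-26/5}+P^{n_0+1}\cQ$ the function
\[
\cE(t)=(\Psi_t,\Op(g_*)\Psi_t)+\|w_0^{-1/2}W_1\Psi_t\|^2
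\]
satisfies $\int_0^\infty\cE(t)\,dt\leq C_K\|\psi\|_{H^{-1/10}}^2$.
\end{proposition}

We first show that the absorption disposes of forward terms.

\begin{lemma}\label{lem:lyap}
Let $F,g\geq cP^{-12}\varpi$ be deterministic scalar weights. Suppose that there are a corrector $\phi\in S^-(F)$ and a forward term $B$ such that
\begin{equation}\label{eq:super}
\cD(F+\phi)-B+g\in S^-(g+w_0F).
\end{equation}
Let $n_0$ be large in terms of the order of $B$, and put $A=F+\phi+P^{n_0}\varpi\cQ$. Then for large $K$ we have $\Op(A)\geq0$ and
\begin{equation}\label{eq:lyap}
\Op(\cD A)-W\Op(A)-\Op(A)W\leq-\tfrac12\Op(g+P^{n_0+1}\varpi\cQ).
\end{equation}
\end{lemma}
\begin{proof}
Let $A_0=A-\phi$, which is a weight. Lemma~\ref{lem:gard} gives $\Op(A)\geq0$.

At each point, $\phi$ involves only cells at most $9\rho$ ahead, while $w$ involves only cells at least $10\rho$ ahead. So $w$ and $A$ commute, together with their derivatives, and \eqref{eq:anti} gives
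\[
w\#A+A\#w\in2wA_0+S^-(wA_0).
\]
In the same way $V$ commutes with $\cQ$, so $\cV(P^{n_0}\varpi\cQ)\in S(P^{n_0}\varpi\cQ)$.

Now apply $p\cdot\nabla_x$ to $P^{n_0}\varpi\cQ$, using \eqref{eq:Q}. The derivatives of $\varpi$, $e^{3\ell}$ and $\Theta(\ell-2\rho)$ together give $-g'$, where $g'$ is a weight and $g'\geq2P^{n_0+1}\varpi\cQ$. (We use this lemma only with $\theta\leq1$, so that $|\nabla\varpi|\leq\varpi$.) The derivative of $\Theta(13\rho-\ell)$ is supported where $h=P^{1+\delta}$. Its contribution is therefore in
\[
S\Big(P^{n_0-\delta}\varpi\sum_jh_j\sigma_jQ_j\Big)\subset S^-(wA_0).
\]
Finally, $B\in S^-(g+g')$ by Lemma~\ref{lem:forward}.

Thus the left side of \eqref{eq:lyap} has symbol in $-G+S^-(G)$, where $G=g+g'+2wA_0$. Apply Lemma~\ref{lem:gard} to the weight $G-\frac12(g+P^{n_0+1}\varpi\cQ)\geq G/2$.
\end{proof}

On $|p|\leq4K$ we have $w_0\geq cP^2$. In that region, any error in $S(PF)$ is therefore allowed in \eqref{eq:super}.

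We use three Lyapunov functions. The first expresses transience of the speed. Let $F^{(1)}=z^{-1/25}=P^{-1/5}$. Since
\[
\cG z^{-\gamma}=-25a\gamma(d/5-1-\gamma)z^{-\gamma-1}
\]
and $d\geq6$, Proposition~\ref{prop:gen} shows that \eqref{eq:super} holds with $\varpi=1$ and $g^{(1)}=cP^{-26/5}$.

The second controls the time spent within distance $P^5$ of a given cell. Let
\[
\Lambda=\big(z^2+25ad(d-1)b|x|^2\big)^{1/2},\qquad F^{(2)}=z^{-\gamma}\Lambda^{-1},\qquad\gamma=\tfrac1{20}.
\]
A direct computation gives
\[
g^{(2)}:=-\cG F^{(2)}=25azF^{(2)}\Big[\frac{\gamma(d/5-1-\gamma)}{z^2}+\frac{6d/5-2-2\gamma}{\Lambda^2}\Big],
\]
which is comparable to $F^{(2)}/z$. By Proposition~\ref{prop:gen}, \eqref{eq:super} holds with $\varpi=\langle x\rangle^{-1}$. We note that
\begin{equation}\label{eq:F2}
F^{(2)}\leq P^{-21/4},\qquad g^{(2)}\geq cP^{-41/4}\quad\text{for }|x|\leq P^5.
\end{equation}

The third expresses that a particle coming from distance $P^4$ is unlikely to hit the cell.

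\begin{lemma}\label{lem:beam}
Let $\varpi=\langle x\rangle^{-1}$. There are scalar weights $F^{(3)}$ and $g^{(3)}\geq cP^{d+1+4\delta}h$, a corrector $\phi\in S^-(F^{(3)})$ and a forward term $B$ such that
\[
\cD(F^{(3)}+\phi)-B+g^{(3)}\in S^-(g^{(2)}+g^{(3)}+w_0F^{(3)}).
\]
Both $F^{(3)}$ and $\phi$ vanish for $|x|\leq2\rho$.
\end{lemma}
\begin{proof}
Put
\[
m=\frac\ell P,\qquad s_0=P^{2+6\delta},\qquad s=s_0+\frac{2b\,m^3}{3P},\qquad q=\frac{2(\ell-2\rho)}{|x|}-\frac12.
\]
Here $m$ is the time to impact and $s$ is the variance of the impact parameter. Define $F=F^{(3)}$ by
\[
F=\zeta_1P^{d+1+5\delta}\,\Theta(q)\,\Theta(2-\ell P^{\delta-4})\,G,\qquad G=\ell^\delta\Big(\frac{s_0}s\Big)^{(d-1)/2}e^{-|x_\perp|^2/2s}.
\]
On the support of $F$ we have $2\rho+|x|/4\leq\ell\leq2P^{4-\delta}$.

\emph{Derivative bounds.} Let $\kappa=m/\sqrt s+1/P$. We have $m/\sqrt s\leq C\min(mP^{-1-3\delta},\sqrt{P/m})$ and $m\leq2P^{3-\delta}$. Therefore
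\begin{equation}\label{eq:kappa}
\kappa\leq CP^{-\delta},\qquad\kappa^2P^{-1}\leq C/m,\qquad\kappa P^{-2}\leq CP^{-\delta/2}/m.
\end{equation}
A $p$-derivative costs $1/P$ on $\ell$, $P$ or $s$, and $m/\sqrt s$ on $x_\perp/\sqrt s$. An $x$-derivative costs at most $1/\ell+1/\sqrt s=\kappa/m\leq1$. The operator $\cD_0$ fixes $x_\perp$ and $P$, and costs $1/m$. With \eqref{eq:flat}, this gives
\begin{equation}\label{eq:Fder}
\partial_p^\alpha F\in S(\kappa^{|\alpha|}F),\qquad\cD_0\partial_p^\alpha F\in S(\kappa^{|\alpha|}F/m).
\end{equation}
For the second bound we used $[\partial_{p_i},\cD_0]=\partial_{x_i}$.

\emph{Correctors.} We work on $|p|\geq4K$, modulo forward terms and $S^-(F/m)$. By \eqref{eq:kappa}, the terms of $\cV F$ with $|\alpha|>2+2/\delta$ can be dropped. The others are removed by
\[
\phi_1=P^{-1}\sum_{|\alpha|\leq2+2/\delta}c_\alpha\,\cI(\partial^\alpha V)\,\partial_p^\alpha F,
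\]
where $|\alpha|$ is odd. This corrector produces
\[
\cV\phi_1\in P^{-1}(\nabla V\otimes\cI\nabla V):\nabla_p^2F+S\big((\kappa^3P^{-1}+\kappa P^{-2})F\big).
\]
Add $\phi_2=P^{-1}\cC(\nabla V\otimes\cI\nabla V):\nabla_p^2F$, for which $\cV\phi_2\in S(\kappa^3P^{-1}F)$. These errors lie in $S^-(F/m)$ by \eqref{eq:kappa}. By \eqref{eq:Fder}, so do the terms in which $\cD_0$ falls on a coefficient $\partial_p^\alpha F$. Using \eqref{eq:Dmatrix}, we obtain
\begin{equation}\label{eq:parax}
\cD(F+\phi_1+\phi_2)\equiv p\cdot\nabla_xF+bP^{-1}(1-\hat p\otimes\hat p):\nabla_p^2F.
\end{equation}
Take $\phi=\zeta_3(\phi_1+\phi_2)$. On $|p|\leq4K$ all terms are in $S(PF)$.

\emph{The main term.} We compute
\[
\nabla_p|x_\perp|^2=2mx_\perp,\qquad(1-\hat p\otimes\hat p):\nabla_p^2|x_\perp|^2=2(d-1)m^2-2|x_\perp|^2/P^2.
\]
Hence, up to $S(\kappa P^{-2}F)$, the last term of \eqref{eq:parax} equals $\beta F$, where
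\[
\beta=\frac{bm^2}P\Big(\frac{|x_\perp|^2}{s^2}-\frac{d-1}s\Big).
\]
On the other hand, $p\cdot\nabla_xG=-(\delta/m+\beta)G$. The two terms containing $\beta$ cancel.

It remains to apply $p\cdot\nabla_x$ to the two cutoffs. On the support of $\Theta'(q)$,
\[
p\cdot\nabla_xq=-\frac{2P}{|x|}\Big(1-\frac{\ell(\ell-2\rho)}{|x|^2}\Big)\leq-\frac P{|x|}.
\]
So this cutoff contributes minus a weight. Let $g^{(3)}$ be the sum of that weight and $\delta F/m$. On the support of $h$ both cutoffs equal one, $G\geq c$ and $m\leq C/P$. This gives the stated lower bound on $g^{(3)}$.

The derivative of the other cutoff is supported where $\ell\approx P^{4-\delta}$. There $s_0/s\leq CP^{-6+9\delta}$, and the contribution has order
\[
(d+1+5\delta)+(\delta-3)+4\delta+\tfrac{d-1}2(9\delta-6)\leq1-2d+6d\delta\leq-10.7.
\]
By \eqref{eq:F2} it lies in $S^-(g^{(2)})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
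Choose $n_0$ large enough for all three Lyapunov functions, and then take $K$ large.

Apply Lemma~\ref{lem:lyap} to $F^{(1)}$ and integrate $\frac d{dt}(\Psi,\Op(A)\Psi)$. Since $\psi$ is deterministic, $Q_j\psi=0$ for all $j$, and the part of $A$ containing $\cQ$ vanishes on it. Thus
\begin{equation}\label{eq:step1}
\int_0^\infty(\Psi_t,\Op(g_*)\Psi_t)\,dt\leq C\|P^{-1/10}\psi\|^2.
\end{equation}

Next, fix $j$. Apply Lemma~\ref{lem:lyap} to $F=F^{(2)}_j+F^{(3)}_j$ and $g=g^{(2)}_j+g^{(3)}_j$, with $\varpi=\langle x-j\rangle^{-1}$. Call the resulting symbol $A^j$, and let $G^j=g+P^{n_0+1}\varpi\cQ$. The vector $Q_j\Psi$ vanishes at $t=0$ and solves \eqref{eq:damped} with the source $i[V,Q_j]\Psi$. Hence
\begin{equation}\label{eq:step2}
\frac12\int_0^T(Q_j\Psi,\Op(G^j)Q_j\Psi)\,dt\leq\int_0^T2\operatorname{Re}\big(\Psi,Q_j\Op(A^j)\,i[V,Q_j]\Psi\big)\,dt.
\end{equation}

The commutator $[V,Q_j]$ vanishes for $|x-j|>\rho$. When the right side is expanded by \eqref{eq:moyal}, each term is therefore supported in $|x-j|\leq\rho$, and the remainders decay rapidly in $x-j$. On this ball $F^{(3)}_j$ and its corrector vanish, and $F^{(2)}_j\leq P^{-21/4}$. Moreover, the projections occurring in $\cQ(x,p)$ commute with $Q_j$ and with $V(t,x)$. So the sum of these symbols over any finite set of cells lies, uniformly, in
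\[
S(P^{-21/4}+P^{n_0}\cQ)\subset S^-(g_*),\qquad\text{with }\varpi=1.
\]
Lemma~\ref{lem:gard}, \eqref{eq:step1} and \eqref{eq:step2} give
\begin{equation}\label{eq:step3}
\sum_j\int_0^\infty(Q_j\Psi,\Op(G^j)Q_j\Psi)\,dt\leq C\|P^{-1/10}\psi\|^2.
\end{equation}

Finally, the symbol of $W_1P^{d+\delta}W_1$ is in $S(P^{d+1+2\delta}w_1)$, and $P^{d+1+3\delta}h_j\in S^-(G^j)$ by Lemma~\ref{lem:beam}. Two applications of Lemma~\ref{lem:gard} yield
\begin{align*}
\|P^{(d+\delta)/2}W_1\Psi\|^2&\leq\big(\Psi,\Op(g_*+P^{d+1+3\delta}w_1)\Psi\big)\\
&\leq(\Psi,\Op(g_*)\Psi)+\sum_j(Q_j\Psi,\Op(G^j)Q_j\Psi).
\end{align*}
Now integrate and use \eqref{eq:step1} and \eqref{eq:step3}.
\end{proof}

From now on $K$ is fixed. Since $w_0\leq CP^{-26/5}$, we have
\begin{equation}\label{eq:Ebounds}
\|w_0^{1/2}\Psi_t\|^2+\|P^{-13/5}\Psi_t\|^2+\|w_0^{-1/2}W\Psi_t\|^2\leq C\cE(t).
\end{equation}

\section{From the damped to the true dynamics}\label{sec:wave}
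In this section we construct $\psi^+$ and prove parts (i) and (ii) of Theorem~\ref{thm:main}. Call a random operator \emph{covariant} if it is a function of $V$ and translating $V$ conjugates it by the same translation. The next proposition uses the fact that $w_0$ is integrable in $p$.

\begin{proposition}\label{prop:wave}
Let $U$ be a covariant unitary and $Z$ a covariant contraction. Suppose that
\begin{equation}\label{eq:hyp}
1-Z^*Z\geq cw_0,\qquad1-ZZ^*\geq cw_0,\qquad U-Z=w_0^{1/2}Rw_0^{1/2}\ \text{ with }\|R\|\leq C.
\end{equation}
Then the strong limit $\cW=\lim_nU^{-n}Z^n$ exists on $\cH$. Every vector in its range lies almost surely in the absolutely continuous subspace of $U$. For a deterministic Schwartz function $\psi$,
\begin{equation}\label{eq:close}
\|\cW\psi-\psi\|^2\leq2\eps_0+CM\eps_0^{1/2},\qquad\eps_0=\|\psi\|^2-\lim_n\|Z^n\psi\|^2,\quad M=\|w_0^{-1/2}\hat\psi\|_\infty.
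\end{equation}
\end{proposition}
\begin{proof}
For covariant $X$ put $\|X\|_2^2=(2\pi)^d\,\E\|X1_{[0,1]^d}\|_{\rm HS}^2$, with inner product $\langle\cdot,\cdot\rangle$. Decomposing into unit cubes and using stationarity gives $\|X^*\|_2=\|X\|_2$. Since $\E X^*X$ is a Fourier multiplier, we also have $\|X\hat\psi(p)\|_2=\|X\psi\|$.

Let $X_n=Z^n\hat\psi(p)$ and $\eps_m=\|X_m\|_2^2-\lim_n\|X_n\|_2^2$. The first two conditions in \eqref{eq:hyp} give telescoping sums, so
\begin{equation}\label{eq:smooth}
\sum_{n\geq m}\|w_0^{1/2}X_n\|_2^2\leq C\eps_m,\qquad\sum_{n\geq0}Z^nw_0Z^{*n}\leq C.
\end{equation}
The second bound implies $\sum_nX_nX_n^*\leq CM^2$. Hence, uniformly in $k\in\Z$,
\begin{equation}\label{eq:rosen}
\sum_n\|w_0^{1/2}U^kX_n\|_2^2=\sum_n\|X_n^*U^{-k}w_0^{1/2}\|_2^2\leq CM^2\int w_0\,dp.
\end{equation}

Fix $k\geq0$ and let $r_n=\langle X_{n+k},U^kX_n\rangle$. Then
\[
r_{n+1}-r_n=\langle(Z-U)X_{n+k},U^kX_{n+1}\rangle+\langle U^{1-k}X_{n+k},(Z-U)X_n\rangle.
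\]
By \eqref{eq:hyp}, \eqref{eq:smooth}, \eqref{eq:rosen} and Cauchy--Schwarz, $\sum_{n\geq m}|r_{n+1}-r_n|\leq CM\eps_m^{1/2}$. Since $\|(Z-U)X_n\|_2\to0$, we have $r_n\to\lim_n\|X_n\|_2^2$. It follows that
\[
\|X_{m+k}-U^kX_m\|_2^2\leq2\eps_m+CM\eps_m^{1/2}
\]
for all $k$. So $U^{-n}Z^n\psi$ is Cauchy, and the case $m=0$ gives \eqref{eq:close}. The operators $U$ and $Z$ commute with multiplication by bounded functions of $\omega$. Products of such functions with Schwartz functions span a dense subspace of $\cH$, so $\cW$ exists on $\cH$.

For absolute continuity it again suffices to consider a Schwartz function $\psi$. Along a subsequence of $k$, almost surely $U^{-k}Z^{k+n}\psi\to U^n\cW\psi$ for every $n\geq0$. Fix such an $\omega$. For $\varphi\in L^2(\R^d)$, Fatou's lemma and \eqref{eq:smooth} give
\[
\sum_{n\geq0}|(\varphi,U^n\cW\psi)_{L^2}|^2\leq\liminf_k\sum_{n\geq0}|(U^k\varphi,Z^{k+n}\psi)_{L^2}|^2\leq C\|\varphi\|_{L^2}^2\|w_0^{-1/2}\psi\|^2.
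\]
Taking $\varphi=(\cW\psi)(\omega)$ shows that the spectral measure of this vector has an $L^2$ density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts \textup{(i)} and \textup{(ii)}]
Let $Z(t,s)$ be the propagator generated by $-i(H_0+V)-w_0$, and let $Z=Z(1,0)$. Then
\begin{gather*}
1-Z^*Z=2\int_0^1Z(s,0)^*w_0Z(s,0)\,ds,\qquad1-ZZ^*=2\int_0^1Z(1,s)w_0Z(1,s)^*\,ds,\\
U-Z=\int_0^1U(1,s)w_0Z(s,0)\,ds.
\end{gather*}
By (A1), these propagators, their inverses and their adjoints are bounded on every Sobolev space. This gives \eqref{eq:hyp}.

For $t\geq s$, the difference $\Xi_t=Z(t,s)\Psi_s-\Psi_t$ solves $\partial_t\Xi=-i(H_0+V)\Xi-w_0\Xi+W_1\Psi$. Therefore
\begin{equation}\label{eq:compare}
\frac d{dt}\|\Xi\|^2+\|w_0^{1/2}\Xi\|^2\leq\|w_0^{-1/2}W_1\Psi\|^2\leq\cE(t).
\end{equation}
In particular $\sup_{n\geq k}\|Z^{n-k}\Psi_k-\Psi_n\|^2\leq\int_k^\infty\cE$, which tends to zero. By Proposition~\ref{prop:wave}, the limit
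\[
\psi^+:=\lim_nU^{-n}\Psi_n=\lim_kU^{-k}\cW\Psi_k
\]
exists and satisfies (i). Since $\int\|W\Psi_t\|^2dt<\infty$, Duhamel's formula between integer times gives
\begin{equation}\label{eq:shadow}
\|U(t,0)\psi^+-\Psi_t\|\to0\qquad(t\to\infty).
\end{equation}
The map $\psi\mapsto\psi^+$ is a linear contraction and extends to $L^2(\R^d)$. Each of (i)--(iii) passes to limits in $\psi$.

For (ii), take $s=0$ in \eqref{eq:compare}. With Proposition~\ref{prop:main} and \eqref{eq:Ebounds} this yields
\[
\|\psi^+-\cW\psi\|^2\leq C\|\psi\|_{H^{-1/10}}^2,\qquad\eps_0=2\int_0^\infty\|w_0^{1/2}(\Psi+\Xi)\|^2dt\leq C\|\psi\|_{H^{-1/10}}^2.
\]
We may assume $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$. For $\psi_L$ we then have $\|\psi_L\|_{H^{-1/10}}\leq CL^{-1/10}$ and $M\leq CL^{\delta/2}$. Now \eqref{eq:close} proves (ii).
\end{proof}

\section{Spectral and dynamical consequences}\label{sec:cons}

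\begin{proof}[Proof of Theorem~\ref{thm:main}, part \textup{(iii)}]
By \eqref{eq:shadow} we may work with $\Psi_t$, and $\|\Psi_t\|\to\|\psi^+\|$. The function $\|P^{-3}\Psi_t\|^2$ is integrable and has bounded derivative, so it tends to zero. Thus $\|P^{-c}\Psi_t\|\to0$ for every $c>0$. Also, if $A$ has order zero, then \eqref{eq:Ebounds} gives
\begin{equation}\label{eq:ito}
\frac d{dt}(\Psi,\Op(A)\Psi)=(\Psi,\Op(\cD A)\Psi)+O(\cE(t)).
\end{equation}

\emph{Speed and position.} Fix $\xi\in\R^d$ and $\gamma>0$. Let $y$ solve $y''=v^2|\xi|^2y$ with $y(0)=1$ and $y'(0)=25a\gamma$. For $0\leq t\leq T$ put
\[
F=e^{i\xi\cdot x/T}\,y^{-d/5}\exp\Big(-\frac{y'}{25ay}\,\frac zT\Big),\qquad y=y(1-t/T).
\]
From \eqref{eq:G} one checks that $(\partial_t+\cG)F=0$. Since $y'/y\geq c>0$, the real and imaginary parts of $F$ satisfy the hypothesis of Proposition~\ref{prop:gen} with $g=1$, uniformly in $T$.

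Let $\phi$ be the corrector. By Lemma~\ref{lem:forward}, the real and imaginary parts of $\cD(F+\phi)$ lie in $S(P^{-1/2}g_*)$. By \eqref{eq:fixedK} and \eqref{eq:ito}, the quantity $(\Psi_t,\Op(F+\phi)\Psi_t)$ changes by at most $C\int_s^\infty\cE$ between $t=s$ and $t=T$. The contribution of $\phi$ is at most $C\|P^{-1/2}\Psi_t\|$. For fixed $s$, the operator $\Op(F(s))$ converges strongly to $y(1)^{-d/5}$ as $T\to\infty$. Letting $T\to\infty$ and then $s\to\infty$, we get
\begin{equation}\label{eq:joint}
\big(\Psi_T,e^{i\xi\cdot x/2T}e^{-\gamma P^5/T}e^{i\xi\cdot x/2T}\Psi_T\big)\to\|\psi^+\|^2\Big(\cosh(v|\xi|)+25a\gamma\frac{\sinh(v|\xi|)}{v|\xi|}\Big)^{-d/5}.
\end{equation}
At $\xi=0$ the last factor is $(1+25a\gamma)^{-d/5}$, the Laplace transform of $|p|^5$ under $\mu$. This identifies the limit law of $|p|/T^{1/5}$. In particular these laws are tight, so we may let $\gamma\to0$ in \eqref{eq:joint}. L\'evy's continuity theorem gives the law of the position.

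\emph{Direction of the momentum.} Let $\mathsf Y$ be a real spherical harmonic with $\Delta_S\mathsf Y=-k\mathsf Y$ and $k>0$. Let $\chi\in C_c^\infty(0,\infty)$ be real, let $L=T^{1/5}$, and put
\[
f=\mathsf Y(\hat p)\,\chi(|p|/L)\,e^{-kb(T-t)/|p|^3},\qquad T-L^4\leq t\leq T.
\]
Then $\partial_tf+b|p|^{-3}\Delta_Sf=0$, $|\partial_p^\alpha f|\leq CL^{-|\alpha|}$ and $|\partial_t\partial_p^\alpha f|\leq CL^{-3-|\alpha|}$. By \eqref{eq:ang}, $\cD(f+\phi)$ is a forward term plus a symbol whose operator norm is $O(L^{-5})$. Also $\|\Op(\phi)\|\leq CL^{-2}$, and $|f|\leq Ce^{-cL}$ at $t=T-L^4$. Thus \eqref{eq:ito} gives
\[
|(\Psi_T,\mathsf Y(\hat p)\chi(|p|/L)\Psi_T)|\leq CL^{-1}+C\int_{T-L^4}^\infty\cE\to0.
\]
Every limit point of the law of $p/T^{1/5}$ is therefore rotation invariant, and so equals $\|\psi^+\|^2\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
Take a unit vector $\psi$ with $\hat\psi\in C_c^\infty(\{p_1>1\})$. The Heisenberg equations give $\|x_1U^n-U^n(x_1+np_1)\|\leq Cn^2$. Apply this operator to $p_1^{-1}\psi_L$ and pair with $\psi_L$. The vectors $p_1^{-1}\psi_L$, $x_1\psi_L$ and $x_1p_1^{-1}\psi_L$ all have norm $O(L^{-1})$. Hence for each $n\geq1$,
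\[
|(\psi_L,U^n\psi_L)_{L^2}|\leq C_nL^{-1}\qquad\text{for every }\omega.
\]
So the spectral measure of $\psi_L$ converges weakly to normalized arc length, uniformly in $\omega$.

Let $I$ be an open arc. Then $\|1_I(U)\psi_L\|\geq c_I>0$ for large $L$. By (ii), $1_I(U)(\psi_L)^+\neq0$ for some $L$. By (i), $U$ has absolutely continuous spectrum in $I$ with positive probability. This event is invariant under translations of $V$, which act ergodically by (A2) and (A3), so it has probability one. Intersect over a countable base of arcs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The operator $\E\,U(t,0)^*1_{\{|p|\geq t^{1/5}\}}U(t,0)$ commutes with translations, so it is a multiplier $m_t(p)$ with $0\leq m_t\leq1$. By (ii) and (iii), there is $\varphi\in L^2(\R^d)$ with $\liminf_t\int m_t|\hat\varphi|^2>0$. For any $M>0$,
\[
\int m_t|\hat\varphi|^2\leq M\int m_t|\hat\psi|^2+\int_{\{|\hat\varphi|^2>M|\hat\psi|^2\}}|\hat\varphi|^2.
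\]
The last term tends to zero as $M\to\infty$, which proves the claim.
\end{proof}

\section{Modifications for the kicked potential}\label{sec:kick}
We now prove Theorem~\ref{thm:kick}. The scheme is the same, but no correctors are needed. Take $K$ large again, and put
\[
w_0=\tfrac12(K/2P)^{d+\delta},\qquad\vartheta=(1-w_0)^{1/2},\qquad\Pi(x)=\prod_j(1-\chi_jQ_j),\qquad\chi=\Theta(2\rho-|x|).
\]
The symbol $1-\Pi$ is a weight, comparable to $\sum_j\chi_jQ_j$. The two damped evolutions are
\[
Z=U\vartheta,\qquad\Psi_{n+1}=U\Pi\vartheta\Psi_n,\quad\Psi_0=\psi.
\]
With $\xi_n=(1-\Pi)\vartheta\Psi_n$, we claim the following analogue of Proposition~\ref{prop:main}:
\begin{equation}\label{eq:kmain}
\sum_{n\geq0}\Big(\|P^{-11/10}\Psi_n\|^2+\|w_0^{-1/2}\xi_n\|^2\Big)\leq C_K\|\psi\|_{H^{-1/10}}^2.
\end{equation}

\emph{One period.} Let $\cS F(x,p)=F(x+p,p)$, so that $e^{iH_0}\Op(F)e^{-iH_0}=\Op(\cS F)$. For deterministic scalar $u$, the expansion of $e^{iV}\#u\#e^{-iV}$ is a series in the $\partial_p^\alpha u$, whose coefficients are polynomials in the derivatives of $V$ at $x$. Its expectation is
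\[
\cM u\sim u+D\Delta_pu+\sum_{|\alpha|\geq3}c'_\alpha\partial_p^\alpha u.
\]
The operator $\Pi(x)$ and all its derivatives contain the factor $\prod_{|x-j|\leq\rho}\E_j$. Between two copies of $\Pi$, we may therefore replace $e^{iV}\#u\#e^{-iV}$ by $\cM u$, up to a negligible symbol.

Suppose that $F$, $\cS F$ and $g$ are deterministic scalar weights, that $\cS F\geq cP^{-k}\varpi$, and that
\begin{equation}\label{eq:ksuper}
\cM\cS F-F+g\in S^-(g+w_0\cS F).
\end{equation}
Every nonleading term in $\vartheta\#\Pi\#\cM\cS F\#\Pi\#\vartheta$ contains a derivative of $\vartheta$ or of $\Pi$. The weight $1-\vartheta^2\Pi^2$ is at least $w_0$ and is comparable to $w_0+1-\Pi$. So this product lies in $F-G+S^-(G)$, where $G=g+(1-\vartheta^2\Pi^2)\cS F$. Lemma~\ref{lem:gard} gives
\begin{equation}\label{eq:klyap}
\vartheta\Pi U^*\Op(F)U\Pi\vartheta\leq\Op(F)-\tfrac12\Op(g+w_0\cS F).
\end{equation}
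On $|p|\leq2K$ we have $w_0\geq c$, so any error in $S^-(\cS F)$ is allowed there.

\emph{Lyapunov functions.} Since $d\geq3$, the function $F^{(1)}=P^{-1/5}$ satisfies \eqref{eq:ksuper} with $\varpi=1$ and $g^{(1)}=cP^{-11/5}$.

For the other two take $\varpi=\langle x\rangle^{-3/4}$. Let $\Lambda_0=(|p|^6+|x|^2)^{1/6}$, let $\mathcal K=p\cdot\nabla_x+D\Delta_p$, and put
\[
\mathsf F=\int_0^\infty e^{t\mathcal K}\Lambda_0^{-17/4}\,dt.
\]
The kernel of $e^{t\mathcal K}$ is a Gaussian probability density bounded by $Ct^{-2d}$, and $|\{\Lambda_0\leq r\}|=cr^{4d}$. So the integrand is at most $Ct^{-17/8}$, and it is locally bounded away from the origin for $t\leq1$. Thus $\mathsf F$ is finite and positive off the origin, and $\mathcal K\mathsf F=-\Lambda_0^{-17/4}$. It is smooth there because $\mathcal K$ is hypoelliptic \cite{Hor2}. It is homogeneous of degree $-9/4$ under $(x,p)\mapsto(r^3x,rp)$, so
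\[
\mathsf F\geq c\Lambda_0^{-9/4},\qquad|\partial_x^\beta\partial_p^\alpha\mathsf F|\leq C\Lambda_0^{-9/4-3|\beta|-|\alpha|}.
\]
Let $\Lambda=(P^6+|x|^2)^{1/6}$. By Taylor's formula, $F^{(2)}=\zeta_1\mathsf F+(1-\zeta_1)\Lambda^{-9/4}$ satisfies \eqref{eq:ksuper} with $g^{(2)}=\Lambda^{-17/4}$.

Finally let $F^{(3)}=\sum_{m\geq0}\theta_mf_m$, where $\theta_m=\Theta(2-mP^{\delta-2})$ and
\[
f_m=\zeta_1P^{d+3\delta}(1+m)^\delta\Big(\frac{s_0}{s_m}\Big)^{d/2}e^{-|x+mp|^2/2s_m},\qquad s_m=P^{6\delta}+2D\sum_{i=1}^mi^2.
\]
For $m\geq1$, the function $\cS f_{m-1}$ is a Gaussian in $x+mp$ with variance $s_{m-1}$. A $p$-derivative of $x+mp$ costs $\kappa=m/\sqrt{s_m}\leq C\min(P^{-\delta},m^{-1/2})$. Any other $p$-derivative costs $P^{-1}\leq CP^{-\delta/2}m^{-1/2}$. By the heat equation, $1+D\Delta_p$ increases the variance by $2Dm^2$, up to a relative error $\kappa^4+\kappa/P+P^{-2}$. The remaining terms of $\cM$ cost $(\kappa+1/P)^3$. Hence
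\[
\cM\cS(\theta_{m-1}f_{m-1})\in\theta_{m-1}\Big(\frac m{m+1}\Big)^\delta f_m+S^-(\theta_{m-1}f_m/m).
\]
Summing over $m$ gives $\cM\cS F^{(3)}-F^{(3)}\in-g^{(3)}+e+S^-(g^{(3)})$, where
\[
g^{(3)}=f_0+\sum_{m\geq1}\theta_{m-1}\Big(1-\Big(\frac m{m+1}\Big)^\delta\Big)f_m,\qquad e=\sum_{m\geq1}(\theta_{m-1}-\theta_m)f_m.
\]
Only $m\approx P^{2-\delta}$ contribute to $e$. It is negligible on $|x|\geq P^3$, and its order is at most $d+5\delta+\frac d2(9\delta-6)\leq-5$. So $e\in S^-(g^{(2)})$. Therefore $F=F^{(2)}+F^{(3)}$ satisfies \eqref{eq:ksuper} with $g=g^{(2)}+g^{(3)}$.

\emph{Proof of \eqref{eq:kmain}.} Inequality \eqref{eq:klyap} for $F^{(1)}$ bounds the first sum. Next apply \eqref{eq:klyap} for $F_j$ to the vector $Q_j\Psi_n$. The vectors $Q_j\Psi_{n+1}$ and $U\Pi\vartheta Q_j\Psi_n$ differ by a term containing $[Q_j,e^{-iV}]$, which is supported in $|x-j|\leq\rho$. On that ball $\cS F^{(2)}_j$ has order $-9/4$, and $\cS F^{(3)}_j$ is negligible because $m^2P^2/s_m\geq cP^\delta$. As after \eqref{eq:step2}, the commutator terms sum over $j$ to a symbol of order $-9/4<-11/5$. They are therefore controlled by the first sum, and
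\[
\sum_{n,j}\big(Q_j\Psi_n,\Op(g_j+w_0\cS F_j)Q_j\Psi_n\big)\leq C\|P^{-1/10}\psi\|^2.
\]
The symbol of $\vartheta(1-\Pi)P^{d+\delta}(1-\Pi)\vartheta$ lies in $S(P^{d+\delta}\sum_j\chi_jQ_j)$. By Lemma~\ref{lem:gard}, this operator is at most $\Op(P^{-11/5}+P^{d+2\delta}\sum_j\chi_jQ_j)$. Now fix $K$. Since $g\geq f_0+g^{(2)}$, we have $P^{d+2\delta}\chi\in S(P^{-\delta}g)$. An application of \eqref{eq:fixedK} for each $j$ completes the proof of \eqref{eq:kmain}.

\begin{proof}[Proof of Theorem~\ref{thm:kick}]
We have $1-Z^*Z=w_0$, $1-ZZ^*=Uw_0U^*$ and $U-Z=U(1-\vartheta)$. Since $U^{\pm1}$ is bounded on Sobolev spaces, \eqref{eq:hyp} holds. The difference $\Xi_n=Z^{n-s}\Psi_s-\Psi_n$ satisfies $\Xi_{n+1}=U(\vartheta\Xi_n+\xi_n)$, so
\[
\|\Xi_{n+1}\|^2-\|\Xi_n\|^2+\tfrac12\|w_0^{1/2}\Xi_n\|^2\leq3\|w_0^{-1/2}\xi_n\|^2.
\]
This replaces \eqref{eq:compare}. The construction of $\psi^+$, the proofs of (i) and (ii), and the proof of Theorem~\ref{thm:ac} now apply with sums in place of time integrals.

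For the limit law, let $f$ be Schwartz and put $u_n=e^{(T-n)D\Delta_p}[f(\cdot/\sqrt T)]$ for $0\leq n\leq T$. Then $|\partial^\alpha u_n|\leq C_\alpha P^{-|\alpha|}$, and $\cM u_{n+1}-u_n$ has order $-3$, uniformly in $n$ and $T$. Since $\Pi\vartheta\Psi_n=\Psi_n-(1-\vartheta)\Psi_n-\xi_n$, we get
\[
|(\Psi_{n+1},u_{n+1}\Psi_{n+1})-(\Psi_n,u_n\Psi_n)|\leq C\big(\|P^{-11/10}\Psi_n\|^2+\|w_0^{-1/2}\xi_n\|^2\big).
\]
The right side is summable by \eqref{eq:kmain}. For fixed $s$, the multiplier $u_s$ converges strongly to the constant $(e^{D\Delta}f)(0)$ as $T\to\infty$. Sum from $s$ to $T$, let $T\to\infty$, and then let $s\to\infty$. This proves the claim for Schwartz $f$. The limit measure has the full mass $\|\psi^+\|^2$, so the claim extends to bounded continuous $f$.
\end{proof}

\appendix
\section{A G\aa rding inequality for weights}
We prove Lemma~\ref{lem:gard} by the standard comparison of the Weyl and anti-Wick quantizations.

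\begin{proof}[Proof of Lemma~\ref{lem:gard}]
It suffices to show that $\Op(g+u)\geq0$. Put $g_0=\frac c2P^{-k}\varpi$ and $f=g+u-g_0$. For dyadic $M$ let
\[
\chi_M=\Theta(P/M-1)-\Theta(P/2M-1).
\]
These functions sum to one, are weights uniformly in $M$, and are supported where $P\approx M$. Only $M\geq K/6$ occur.

Let $\mathsf L=\frac14(M^{-\delta}\Delta_x+M^\delta\Delta_p)$. The operator $e^{\mathsf L}$ is convolution with the Wigner function of a Gaussian state. Hence $\Op(e^{\mathsf L}f')\geq0$ whenever $f'\geq0$ pointwise. Define
\[
f_M=\sum_{n<N}\frac{(-\mathsf L)^n}{n!}(\chi_Mf).
\]
We have $\mathsf L^n(\chi_Mf)\prec M^{-\delta n}\chi_Mg$, $g-g_0\geq g/2$ and $u\prec P^{-c'}g$. So for large $K$,
\[
f_M':=f_M+CM^{-k-2}\varpi\,\tilde\chi_M\geq0,
\]
where $\tilde\chi_M$ is a nonnegative cutoff to $P\approx M$ that equals one on the support of $\chi_M$. Taylor's formula gives
\[
e^{\mathsf L}f_M-\chi_Mf=\int_0^1\frac{(-s)^{N-1}}{(N-1)!}\,e^{s\mathsf L}\mathsf L^N(\chi_Mf)\,ds.
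\]
Fix $N$ so large that all derivatives of $\mathsf L^N(\chi_Mf)$ are $O(M^{-k-2}\varpi)$. Then all derivatives of $\chi_Mf-e^{\mathsf L}f_M'$ are $O(M^{-k-2}\langle P/M\rangle^{-k-3}\varpi)$. Summing over $M$, we obtain
\[
\Op(g+u)\geq\Op(g_0+r),
\]
where all derivatives of $r$ are $O(P^{-k-1}\varpi)$.

Let $J=P^{k/2}\varpi^{-1/2}$, the product of a Fourier multiplier and a multiplication operator. It is a bijection of the Schwartz space. By \eqref{eq:moyal}, $J\Op(g_0)J^*=c/2+O(K^{-\delta})$ in norm. By the calculus with $\delta=0$, $\|J\Op(r)J^*\|\leq CK^{-1}$. Thus $\Op(g_0+r)\geq0$ for large $K$. The operator norm bounds involve only finitely many derivatives, which gives the last assertion of the lemma.
\end{proof}

\begin{thebibliography}{HKOS}
\bibitem[ADLP]{ADLP} B.~Aguer, S.~De Bi\`evre, P.~Lafitte and P.~E.~Parris, \emph{Classical motion in force fields with short range correlations}, J. Stat. Phys. 138 (2010); arXiv:0906.4676.
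\bibitem[BDH1]{BDH} A.~Black, R.~Drogin and F.~Hern\'andez, \emph{Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem[BDH2]{BDH2} A.~Black, R.~Drogin and F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.
\bibitem[Bou]{Bou} J.~Bourgain, \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential}, J. Anal. Math. 77 (1999).
\bibitem[DK]{DK} D.~Dolgopyat and L.~Koralov, \emph{Motion in a random force field}, Nonlinearity 22 (2009); arXiv:0903.0425.
\bibitem[DH]{DH} R.~Ducatez and F.~Huveneers, \emph{Anderson localisation for periodically driven systems}, arXiv:1607.07353.
\bibitem[EKS]{EKS} M.~B.~Erdo\u gan, R.~Killip and W.~Schlag, \emph{Energy growth in Schr\"odinger's equation with Markovian forcing}, Comm. Math. Phys. 240 (2003).
\bibitem[ESY]{ESY} L.~Erd\H os, M.~Salmhofer and H.-T.~Yau, \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. 200 (2008).
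\bibitem[EY]{EY} L.~Erd\H os and H.-T.~Yau, \emph{Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl. Math. 53 (2000).
\bibitem[GFZ]{GFZ} L.~Golubovi\'c, S.~Feng and F.-A.~Zeng, \emph{Classical and quantum superdiffusion in a time-dependent random potential}, Phys. Rev. Lett. 67 (1991).
\bibitem[HKOS]{HKOS} P.~D.~Hislop, K.~Kirkpatrick, S.~Olla and J.~Schenker, \emph{Transport of a quantum particle in a time-dependent white-noise potential}, arXiv:1807.08317.
\bibitem[Hoe]{Hoe} W.~Hoeffding, \emph{A class of statistics with asymptotically normal distribution}, Ann. Math. Statist. 19 (1948).
\bibitem[H\"o1]{Hor2} L.~H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).
\bibitem[H\"o2]{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem[KP]{KP} H.~Kesten and G.~Papanicolaou, \emph{A limit theorem for stochastic acceleration}, Comm. Math. Phys. 78 (1980).
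\bibitem[LSSW]{LSSW} Q.~Li, J.~Shen, R.~Shi and L.~Wang, \emph{Perturbations of self-adjoint operators in semifinite von Neumann algebras: Kato--Rosenblum theorem}, arXiv:1706.09566.
\bibitem[OAI]{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, github.com/openai/math.
\bibitem[PSV]{PSV} G.~Papanicolaou, D.~Stroock and S.~R.~S.~Varadhan, \emph{Martingale approach to some limit theorems}, Duke Turbulence Conference, Duke Univ. Math. Ser. III, 1977.
\bibitem[Pea]{Pea} D.~B.~Pearson, \emph{A generalization of the Birman trace theorem}, J. Funct. Anal. 28 (1978).
\bibitem[Ros]{Ros} M.~N.~Rosenbluth, \emph{Comment on ``Classical and quantum superdiffusion in a time-dependent random potential''}, Phys. Rev. Lett. 69 (1992).
\bibitem[SW]{SW} A.~Soffer and W.-M.~Wang, \emph{Anderson localization for time periodic random Schr\"odinger operators}, arXiv:math/0209091.
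\bibitem[SD]{SD} E.~Soret and S.~De Bi\`evre, \emph{Stochastic acceleration in a random time-dependent potential}, arXiv:1409.2098.
\end{thebibliography}

\end{document}
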